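\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Hp{\mathbb{H}^2}
\def\tG{\tilde{\Gamma}}
\def\cC{\mathcal{C}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Complete surfaces and branched characteristic nets]
{Isometric Immersion of Complete Surfaces with Negative Gauss Curvature and Branched Characteristic Nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Large weak solutions of the Gauss-Codazzi system are constructed for metrics $B(x,y)^2dx^2+dy^2$ with Gauss curvature $-k^2<0$, without symmetry or decay. If $\partial_y(B^2k)>0$, the Cauchy problem with large measurable data whose Riemann invariants have opposite signs has a global $L^\infty_{loc}$ solution. An example shows that the monotonicity cannot be omitted. A complete simply connected surface on which $B^2k$ has positive outward derivative near infinity admits a $C^{1,1}_{loc}$ isometric immersion into $\R^3$. For the entire hyperbolic plane we obtain a $C^{1,1}$ isometric immersion with principal curvatures less than $6$ in absolute value, so that Hilbert's theorem fails in this class. The solutions are made of exact solutions of Goursat problems, joined along characteristics.
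\end{abstract}

\maketitle

\section{Introduction}

To immerse a simply connected surface isometrically into $\R^3$ one has to solve its Gauss-Codazzi system, which is hyperbolic when the Gauss curvature $K=-k^2$ is negative; see the book \cite{HH}. On complete surfaces there are strong obstructions to smooth solutions. Hilbert \cite{Hi} excluded the hyperbolic plane $\Hp$, and Efimov \cite{E64,E68} excluded all complete surfaces with $\sup K<0$ or with $|\nabla(1/k)|$ bounded. The existence theorems of Hong \cite{H} and Cao-Han-Huang-Wang \cite{CHHW} concern surfaces of finite total curvature, with further restrictions on the oscillation of $K$. In the class $C^1$ there is no obstruction \cite{Ku}, but there is no second fundamental form either. We work in the intermediate class $C^{1,1}$, which corresponds to $L^\infty$ weak solutions.

Weak solutions were obtained for special families of metrics by Chen-Slemrod-Wang \cite{CSW}, Christoforou \cite{Ch}, Cao-Huang-Wang \cite{CHW15}, Christoforou-Slemrod \cite{CS} and Li \cite{Li20}. Our starting point is the theorem of Cao-Huang-Wang \cite{CHW}. They solved the Cauchy problem with large data on a strip of finite width for $g=B(y)^2dx^2+dy^2$, assuming that $B'\le0$, that $B^2k$ is nondecreasing, and that the initial Riemann invariants have opposite signs. Recently Li \cite{Li26} used the condition $\partial_y(B^2k)\ge0$ to construct $W^{2,p}$ immersions, $p<\infty$, of bounded rectangles when $B=B(x,y)$, and of strips of finite width when $B=B(y)$. To our knowledge, none of these methods reaches the whole of a complete surface excluded by Hilbert or Efimov; in particular the hyperbolic metric, which appears in \cite{Li20,Li26}, has been treated only on proper subdomains.

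In this paper we prove the following for $g=B(x,y)^2dx^2+dy^2$. The precise statements are in Section 5.
\begin{itemize}
\item[(a)] If $\partial_y(B^2k)>0$, the Cauchy problem of \cite{CHW} has an $L^\infty_{loc}$ solution on $\R\times[0,T)$, $T\le\infty$. The metric may depend arbitrarily on $x$, and $B_y$ may have either sign. Without the monotonicity there may be no solution, even for smooth periodic data and $B=B(y)$ with $B'\le0$.
\item[(b)] A complete simply connected surface with $y\,\partial_y(B^2k)>0$ for large $|y|$ has a $C^{1,1}_{loc}$ isometric immersion into $\R^3$. It suffices that $|y|^\beta|K|$ be eventually nondecreasing in $|y|$ for some $\beta<4$, or that $\limsup|\nabla(1/k)|<2/\sqrt3$ at infinity.
\item[(c)] The entire hyperbolic plane has a $C^{1,1}$ isometric immersion into $\R^3$ with principal curvatures bounded by $\cot(\pi/18)<6$.
\end{itemize}

The Chaplygin gas formulation in \cite{CHW} keeps the coefficient $h_{11}$ of the second fundamental form positive. We let it change sign across characteristics. Two solutions can be joined along a common asymptotic curve whenever they give it the same torsion, and repeated joining creates branch points, where more than four asymptotic rays meet. Such points go back to Rozendorn (see \cite{Ro92}), who used them to construct complete surfaces with $\sup K<0$, without prescribing the metric. Joining along asymptotic curves was developed for $K=-1$ by Gemmer-Venkataramani \cite{GV} and Shearman-Venkataramani \cite{SV}, and for variable curvature in \cite{PV,DKM}. The idea of inserting branch points recursively to postpone singularities is taken from \cite{SV}. The numerical evidence there indicates principal curvatures of size $e^{c\sqrt R}$ on a hyperbolic disc of radius $R$; by (c), they need not grow at all. Our contribution consists of two rules for inserting branch points which can be iterated indefinitely and which exhaust the surface. The first rests on the sign structure found in \cite{CHW}. The second, for $\Hp$, reproduces a finite list of angles.

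Section 2 contains the weak formulation and the characteristic nets from which the solutions are made. The local $L^\infty$ estimates for general metrics are proved in Section 3, and the uniform estimate for $\Hp$ in Section 4. In Section 5 we state and prove the main theorem and give the example of nonexistence.

\section{Reformulation and Characteristic Nets}

Throughout the paper
$$g=B(x,y)^2dx^2+dy^2,\qquad B_{yy}=k^2B,$$
where $B$ and $k$ are smooth and positive, and $\omega=B\,dx\wedge dy$ is the area form. A complete simply connected surface with $K<0$ has global \emph{geodesic coordinates} of this form with
\begin{equation}\label{geo}
B(x,0)=1,\qquad B_y(x,0)=0
\end{equation}
(see \cite{HH}). We assume \eqref{geo} only where we say so. Write the second fundamental form as $h=B(L\,dx^2+2M\,dxdy+N\,dy^2)$. The Gauss-Codazzi system is
\begin{equation}\label{GC}
LN-M^2=-k^2,\qquad (\nabla_xh)(\partial_y,\cdot)=(\nabla_yh)(\partial_x,\cdot).
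\end{equation}
As in \cite{CHW} we use the symbols $\tG^l_{ij}=\Gamma^l_{ij}+(\delta^l_j\partial_ik+\delta^l_i\partial_jk)/(2k)$, that is,
\begin{gather*}
\tG^1_{11}=\frac{B_x}B+\frac{k_x}k,\qquad
\tG^1_{12}=\lambda:=\frac12\,\partial_y\ln(B^2k),\qquad \tG^1_{22}=0,\\
\tG^2_{11}=-BB_y,\qquad \tG^2_{12}=\frac{k_x}{2k},\qquad \tG^2_{22}=\frac{k_y}k.
\end{gather*}
Where $L>0$, the Riemann invariants $w>z$ are defined by
\begin{equation}\label{RI}
L=\frac{2k}{w-z},\qquad M=-k\,\frac{w+z}{w-z},\qquad N=\frac{2kwz}{w-z}.
\end{equation}
For smooth $w>z$, system \eqref{GC} is equivalent to (see \cite{HH})
\begin{equation}\label{wz}
w_y+zw_x=F(w,z),\qquad z_y+wz_x=F(z,w),
\end{equation}
where
$$F(w,z)=\frac{k_y}kw-\lambda(w+z)+\frac{k_x}{2k}w^2-\Big(\frac{B_x}B+\frac{k_x}{2k}\Big)wz-BB_yw^2z.$$

\subsection{Weak solutions and blocks}

For a smooth vector field $Z$ put
$$\cC(h,Z)=\big(h(\partial_y,\nabla_xZ)-h(\partial_x,\nabla_yZ)\big)\,dx\wedge dy.$$
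This $2$-form does not depend on the coordinates, and the Codazzi equations say that $d(h(\cdot,Z))=\cC(h,Z)$ for all $Z$. Accordingly, a \emph{weak solution} on an open set is a symmetric tensor $h\in L^\infty_{loc}$ which satisfies the Gauss equation a.e.\ and $\int\cC(h,Z)=0$ for all compactly supported $Z$. A weak solution on $\Pi_T=\R\times[0,T)$ with initial data $(w_0,z_0)$ is a symmetric tensor $h\in L^\infty_{loc}(\Pi_T)$ which satisfies the Gauss equation a.e.\ and
\begin{equation}\label{IVP}
\int_{\Pi_T}\cC(h,Z)=\int_\R B\,(L_0Z^1+M_0Z^2)\big|_{y=0}\,dx
\end{equation}
for all $Z$ with compact support in $\Pi_T$. Here $L_0,M_0$ are given by \eqref{RI}. We shall use the following theorem of Mardare \cite{M}.

\begin{Lemma}\label{Mar}
On a simply connected open set, every weak solution is the second fundamental form of a $C^{1,1}_{loc}$ isometric immersion into $\R^3$.
\end{Lemma}

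Along an asymptotic curve $\gamma$ of a smooth solution one has $h(\dot\gamma,\cdot)=\sigma k\,\omega(\dot\gamma,\cdot)$ with $\sigma=\pm1$. Under \eqref{RI}, $\sigma=-1$ for $\dot\gamma=(w,1)$ and $\sigma=1$ for $\dot\gamma=(z,1)$. Thus the flux through $\gamma$ depends on the solution only through a sign.

\begin{Definition}
A \emph{block} is a closed region $Q$ whose boundary is a locally finite union of Lipschitz arcs, called \emph{sides}, each carrying a sign $\sigma=\pm1$, together with a symmetric tensor $h\in L^\infty_{loc}(Q)$ which satisfies the Gauss equation a.e.\ and
\begin{equation}\label{block}
\int_Q\cC(h,Z)=\int_{\partial Q}\sigma k\,\omega(\cdot,Z)
\end{equation}
for all compactly supported $Z$. In the Cauchy problem, a side on $\{y=0\}$ has no sign and contributes the corresponding part of the right-hand side of \eqref{IVP}.
\end{Definition}

Consider a locally finite union of blocks with disjoint interiors, in which common boundary arcs receive the same sign from both blocks. The integrals over these arcs cancel. Hence \emph{the union is again a block}, and if it is the whole surface, or $\Pi_T$, it carries a weak solution.

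\subsection{Characteristic nets}

Let $D$ be a coordinate rectangle in the $(u,v)$-plane, or a triangle
$$\Delta(u_1,v_1)=\{u\le u_1,\ v\le v_1,\ u+v\ge0\}.$$
A \emph{net} is a Lipschitz map $P=(x,y)$ on $D$ which satisfies
\begin{equation}\label{net}
P_{uv}+\tG(P)(P_u,P_v)=0
\end{equation}
in the sense of distributions. Equivalently, $\nabla_u(kP_v)+\nabla_v(kP_u)=0$. This is the classical equation for asymptotic coordinates. A \emph{$u$-line} or \emph{$u$-side} is one along which $u$ varies. Put $J=x_uy_v-x_vy_u$.

\begin{Lemma}\label{netblock}
Let $P$ be a net which is injective on $\partial D$, with $J\ge c>0$ a.e., and let $\sigma=\pm1$. Define $h$ by
\begin{equation}\label{hdef}
h(P_u,\cdot)=\sigma k\,\omega(P_u,\cdot),\qquad h(P_v,\cdot)=-\sigma k\,\omega(P_v,\cdot).
\end{equation}
Then $h$ is well defined a.e.\ and bounded on the closed Jordan domain $Q$ bounded by $P(\partial D)$, it satisfies the Gauss equation, and
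\begin{equation}\label{green}
\int_Q\cC(h,Z)=\int_{\partial D}\sigma k\big(\omega(P_u,Z)\,du-\omega(P_v,Z)\,dv\big).
\end{equation}
In particular, if $D$ is a rectangle, then $Q$ is a block with sign $\sigma$ on the $u$-sides and $-\sigma$ on the $v$-sides.
\end{Lemma}

\begin{proof}
For a Lipschitz map with positive Jacobian, the number of preimages of almost every point equals the degree at that point \cite{FG}. Hence $P$ is a bijection between subsets of full measure of $D$ and $Q$. In the basis $P_u,P_v$, the tensor \eqref{hdef} has zero diagonal entries, and both other entries equal $\sigma kBJ$. It is therefore symmetric and bounded, and satisfies the Gauss equation.

By \eqref{net}, $P_u$ is Lipschitz in $v$ for a.e.\ $u$, $P_v$ is Lipschitz in $u$ for a.e.\ $v$, and
$$\partial_u\big(-\sigma k\,\omega(P_v,Z)\big)-\partial_v\big(\sigma k\,\omega(P_u,Z)\big)=h(P_v,\nabla_uZ)-h(P_u,\nabla_vZ).$$
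Fubini's theorem and the area formula give \eqref{green}.
\end{proof}

Set $\xi=x_u$ and $\eta=-x_v$, so that $J=\xi y_v+\eta y_u$. Since $\tG^1_{22}=0$, the first component of \eqref{net} can be written in the two forms
\begin{equation}\label{coop}
\xi_v=a_1\xi+\lambda y_u\,\eta,\qquad \eta_u=a_2\eta+\lambda y_v\,\xi,
\end{equation}
with the bounded coefficients $a_1=-\tG^1(\partial_x,P_v)$ and $a_2=-\tG^1(\partial_x,P_u)$. The invariant region of \cite{CHW} now takes the following form.

\begin{Lemma}\label{pos}
Suppose that $\lambda,y_u,y_v\ge0$ on $D$, that $\xi\ge0$ where the $v$-lines enter $D$, and that $\eta\ge0$ where the $u$-lines enter $D$. Then $\xi,\eta\ge0$ a.e.\ in $D$.
\end{Lemma}

\begin{proof}
With the integrating factors $\exp(-\int a_1dv)$ and $\exp(-\int a_2du)$, \eqref{coop} becomes a linear Volterra system with nonnegative data and bounded nonnegative kernels. Its unique bounded solution is the sum of the Neumann series, all of whose terms are nonnegative.
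\end{proof}

\section{Local $L^\infty$ Estimates}

In this section lengths and norms are the Euclidean ones of the $(x,y)$-plane. Let $\Omega$ be an open set on which $\lambda>0$. Fix a continuous function $r:\Omega\to(0,1]$ so small that, for each $p\in\Omega$, the closed disc with center $p$ and radius $20r(p)$ lies in $\Omega$, and on this disc
\begin{equation}\label{r}
r(p)\sup|\tG|+r(p)^2\sup|D\tG|\le\frac1{100}.
\end{equation}
Here $|\tG|$ is the norm of $\tG$ as a bilinear map. The next lemma builds a block over a short arc. Its point is that the \emph{height} of the block does not depend on the slope of the arc.

\begin{Lemma}\label{cell}
Let $\tau$ be Lipschitz on $[a,b]$, with $p=(a,\tau(a))\in\Omega$. Put $r=r(p)$ and $\mu=(1+\|\tau'\|_\infty^2)^{-1/2}$, and suppose that the graph of $\tau$ has length $\ell\le\mu r/16$. Let $U,V\in[r/2,2r]$ and $\sigma=\pm1$. Then there is a Lipschitz function $\tau^*$ on $[a,b]$ with
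$$\tau^*(a)=\tau(a)+V,\qquad \tau^*(b)=\tau(b)+U,\qquad \tau^*\ge\tau+r/8,$$
such that $\{a\le x\le b,\ \tau\le y\le\tau^*\}$ is a block contained in $\Omega$. Its bottom and its right side have sign $\sigma$, its left side has sign $-\sigma$, and its top consists of two sides. The same holds with left and right interchanged.
\end{Lemma}

\begin{proof}
\emph{Step 1: The Goursat problem.} Let $\alpha(u)$, $0\le u\le\ell+U$, be the unit speed curve which runs along the graph from $p$ and then vertically upward. Let $\beta(v)=p+(0,v)$, $0\le v\le V$. On $D=[0,\ell+U]\times[0,V]$ we solve
$$P(u,v)=\alpha(u)+\beta(v)-p-\int_0^u\!\!\int_0^v\tG(P)(P_u,P_v).$$
Consider the Lipschitz maps with $P(0,0)=p$ and $|P_u|,|P_v|\le2$, with the distance given by $\max(\|P_u\|_\infty,\|P_v\|_\infty)$. They take values within $12r$ of $p$. By \eqref{r}, the right-hand side maps this set to itself and contracts distances by a factor at most $72/100$. With $G=\sup|\tG|$, the fixed point satisfies
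\begin{equation}\label{close}
|P_u-\alpha'(u)|\le4Gv,\qquad |P_v-(0,1)|\le4Gu.
\end{equation}
In particular $y_v\ge1/2$ on $D$, and $y_u\ge1/2$ for $u>\ell$. Also $|a_1|,|a_2|\le2G$, and $\lambda\circ P$ has a positive minimum.

\smallskip\noindent
\emph{Step 2: The Jacobian.} Let $u<\ell$. Then $\xi(u,0)\ge\mu$, and \eqref{close} gives $|\eta|\le4G\ell\le\mu/400$. The first equation of \eqref{coop} and \eqref{r} yield $\xi\ge\mu/2$. Therefore
$$J\ge\frac\mu4-\frac\mu{200}>0\qquad\text{for }u<\ell,$$
whatever the sign of $y_u$. Since $\eta(0,v)=0$, the second equation of \eqref{coop} gives $\eta(\ell,v)\ge c>0$, where $c$ may depend on all the data of the lemma.

For $u>\ell$ we have $\xi(u,0)=0$, so Lemma \ref{pos} applies to $[\ell,\ell+U]\times[0,V]$ and gives $\xi,\eta\ge0$. Returning to \eqref{coop}, we get $\eta\ge c'$ and then $\xi\ge c''v$ on this rectangle, with $c',c''>0$. In particular $J\ge c'/2$ there.

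\smallskip\noindent
\emph{Step 3: The top.} By Step 2, $x_u$ is bounded below by a positive constant on the side $v=V$, and so is $-x_v$ on the side $u=\ell+U$. The images of these two sides thus form the graph of a Lipschitz function $\tau^*$ on $[a,b]$. On them, respectively,
$$y(u,V)\ge\tau(a)-\ell+r/4,\qquad y(\ell+U,v)\ge\tau(b)+r/2.$$
Since $\ell\le r/16$, this gives $\tau^*\ge\max\tau+r/8$. Hence $P$ is injective on $\partial D$, and Lemma \ref{netblock} applies. The last assertion follows by the substitution $x\mapsto-x$, which preserves $\lambda$.
\end{proof}

\begin{Theorem}\label{fill}
Let $T\le\infty$ and let $\tau_0<T$ be a locally Lipschitz function on $\R$, whose graph is divided in a locally finite way into arcs with arbitrary signs. If $\lambda>0$ on $E=\{\tau_0(x)\le y<T\}$, then $E$ is a block in $\{y<T\}$ with these signs.
\end{Theorem}

\begin{proof}
Take for $\Omega$ a neighborhood of $E$ in $\{y<T\}$. Suppose that a signed locally Lipschitz graph $\tau_n$ in $E$ has been constructed. Choose points $p_j=(x_j,\tau_n(x_j))$, $j\in\mathbb Z$, with $x_j$ increasing from $-\infty$ to $\infty$, which include the endpoints of the signed arcs. Take them so close together that $r(p_j)/r(p_{j+1})\in[1/2,2]$, and that the arc $p_jp_{j+1}$ is shorter than $1/(n+1)$ and satisfies the hypothesis of Lemma \ref{cell} from either end.

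Over $p_j$ erect a vertical segment of length $r(p_j)$ and give it the sign $(-1)^j$. Exactly one of the two segments at the ends of $p_jp_{j+1}$ has the same sign as this arc. Thus one of the two versions of Lemma \ref{cell} provides a block with these three signed sides. Neighboring blocks agree in sign on their common side. Their tops form a signed locally Lipschitz graph $\tau_{n+1}$ with $\tau_n<\tau_{n+1}<T$.

If $\tau_n(x)\to y_*<T$ for some $x$, then the continuity of $r$ gives
$$\liminf_{n\to\infty}\big(\tau_{n+1}(x)-\tau_n(x)\big)\ge r(x,y_*)/8>0,$$
which is absurd. So $\tau_n\uparrow T$, locally uniformly by Dini's theorem. The blocks therefore form a locally finite family with union $E$.
\end{proof}

Theorem \ref{fill} needs a first graph made of characteristics. We produce one for the Cauchy problem, and then for a complete surface. The initial data will be measurable functions with the following properties:
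\begin{equation}\label{data}
\begin{gathered}
w_0,z_0\in L^\infty_{loc}(\R),\qquad z_0\le0\le w_0,\\
\text{near each point, $w_0$ or $-z_0$ has a positive lower bound.}
\end{gathered}
\end{equation}

\begin{Lemma}\label{layer}
Let $g$ be smooth on $\Pi_T$ with $\lambda>0$ for $0<y<T$, and assume \eqref{data}. Then there is a locally Lipschitz $\tau_0:\R\to(0,T)$ such that $\{0\le y\le\tau_0(x)\}$ is a block with initial data $(w_0,z_0)$.
\end{Lemma}

\begin{proof}
Let $X$ be the inverse of $x\mapsto\int_0^x(w_0-z_0)^{-1}$. It is a locally bi-Lipschitz map from an open interval $I$ onto $\R$. Consider the equation
$$P(u,v)=(X(-v),0)+\int_{-v}^u\big(w_0(X(s)),1\big)ds-\iint_{\Delta(u,v)}\tG(P)(P_u,P_v).$$
As in Lemma \ref{cell}, contraction gives a unique solution with $y_u,y_v\ge1/2$ on each sufficiently small triangle, and these solutions agree on overlaps. On the diagonal $v=-u$,
$$P=(X,0),\qquad P_u=(w_0\circ X,1),\qquad P_v=(z_0\circ X,1).$$
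Lemma \ref{pos} gives $\xi,\eta\ge0$. By \eqref{data} and \eqref{coop}, one of $\xi,\eta$ has a positive lower bound on each small triangle, and so has $J$. Since $\lambda>0$ for $y>0$, \eqref{coop} then shows that both $\xi$ and $\eta$ have local positive lower bounds off the diagonal. It follows that $P$ is injective on each small triangle: two distinct points are separated by $y$ if their differences in $u$ and $v$ have a nonnegative product, and by $x$ otherwise.

Choose a locally finite partition $\{u_j\}$ of $I$ for which all the triangles $\Delta(u_{j+1},-u_{j-1})$ are small in this sense. Apply Lemma \ref{netblock} with $\sigma=-1$ to the triangles $\Delta(u_{j+1},-u_j)$ and to the rectangles $[u_j,u_{j+1}]\times[-u_j,-u_{j-1}]$ between them. On the diagonal, the integrand in \eqref{green} is
$$-k\,\omega(P_u+P_v,Z)\,du=B(L_0Z^1+M_0Z^2)\,dx,$$
as required. The images of the triangles fill the region between $y=0$ and a continuous graph. The images of the rectangles fill the region between this graph and a second graph $\tau_0$. The upper sides of the rectangles do not meet the diagonal, so $\tau_0$ is positive and locally Lipschitz.
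\end{proof}

The next lemma is a version of the small data construction of Poznyak \cite{Po}; see also \cite[Lemma 10.3.4]{HH} and \cite{CHHW}. We include a proof because we need the signs of the Riemann invariants. Nothing is assumed about $\lambda$.

\begin{Lemma}\label{strip}
Let $g$ be defined on $\R^2$ and let $Y:\R\to[0,\infty)$ be continuous. There are locally Lipschitz functions $\tau^+>Y$ and $\tau^-<-Y$ such that $\{\tau^-(x)\le y\le\tau^+(x)\}$ is a block.
\end{Lemma}

\begin{proof}
Enlarging $Y$, we may take it smooth. We solve \eqref{wz} with
$$w(x,0)=-z(x,0)=\varepsilon(x)k(x,0),$$
where the smooth function $\varepsilon>0$ is to be chosen. Fix $x_0$ and put
$$\varepsilon_0=\varepsilon(x_0),\quad \theta=\sup_{|x-x_0|\le1}(\varepsilon+|\varepsilon'|),\quad H=Y(x_0)+2,\quad \Lambda=\max_{|y|\le H}k(x_0,y),$$
$$D(x_0)=\{|y|\le H,\ |x-x_0|\le4\Lambda\varepsilon_0(H+1-|y|)\}.$$
In the variables $\bar x=(x-x_0)/\varepsilon_0$ and $(\bar w,\bar z)=(w,z)/\varepsilon_0$, this set does not depend on $\varepsilon$, and the left-hand sides of \eqref{wz} keep their form. Up to errors which are $O(\theta)$ in $C^1$ on bounded sets, the data are $\pm k(x_0,0)$ and the source terms are the linear parts of $F$ with $x$ frozen at $x_0$. This limit problem has the solution $\bar w=-\bar z=k(x_0,y)$.

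Let $m(y)$ be the maximum of
$$|\bar w-k(x_0,y)|+|\bar z+k(x_0,y)|+|\bar w_{\bar x}|+|\bar z_{\bar x}|$$
on the cross-section of $D(x_0)$ at height $y$. While $m\le\min(1,\Lambda)$, characteristics followed toward $y=0$ stay in $D(x_0)$. Integrating the equations and their $\bar x$-derivatives along them gives $m(y)\le C\theta+C|\int_0^ym|$, where $C$ is locally bounded in $x_0$. If $\theta$ is small, Gronwall's inequality and the continuation principle for classical solutions give a smooth solution on all of $D(x_0)$, with
\begin{equation}\label{thin}
\tfrac12\varepsilon k\le w,\,-z\le\tfrac32\varepsilon k\le3\Lambda\varepsilon_0,\qquad 3\varepsilon k|Y'|\le1.
\end{equation}
The smallness required of $\theta$ is locally uniform in $x_0$, so one function $\varepsilon$ serves for all $x_0$. By \eqref{thin}, $D(x_0)\cap D(x_1)$ is a domain of determinacy for both solutions, and they agree on it. We obtain a smooth solution with $z<0<w$ on $\{|y|<Y(x)+2\}$.

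Its asymptotic curves are graphs over the $x$-axis with slopes $1/w$ and $1/z$. By \eqref{thin}, $y-Y(x)$ increases along the first family and decreases along the second. Define $\tau^+$ by following the two families alternately, switching whenever $y-Y(x)$ reaches $1/2$ or $1$. The slopes are locally bounded, so the switching points do not accumulate. Define $\tau^-$ in the same way. Stokes' theorem gives \eqref{block}.
\end{proof}

\section{$L^\infty$ Uniform Estimate on the Hyperbolic Plane}

The bounds of Section 3 may deteriorate from one layer to the next. On $\Hp$ we avoid this by replacing the vertical segments with geodesic rays in suitably chosen directions. In this section $k=1$, lengths are hyperbolic, and $1^\circ=\pi/180$.

\subsection{Tiles and cells}

We recall the classical description of surfaces with $K=-1$ (see \cite{HH,SV}). Let $\varphi$ be a smooth solution of
\begin{equation}\label{SG}
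\varphi_{uv}=\sin\varphi
\end{equation}
on a rectangle, with $0<\varphi<\pi$. Then
\begin{equation}\label{cheb}
g=du^2+2\cos\varphi\,dudv+dv^2,\qquad h=\pm2\sin\varphi\,dudv
\end{equation}
are a metric of curvature $-1$ and a solution of its Gauss-Codazzi system. The principal curvatures have absolute values $\tan(\varphi/2)$ and $\cot(\varphi/2)$. Identity \eqref{block} holds with either prescribed sign on the $u$-sides and the opposite sign on the $v$-sides. A $u$-line has geodesic curvature $\varphi_u$, counted positive when it bends toward decreasing $v$, and symmetrically for $v$-lines. The interior angle is $\varphi$ at the lower left and upper right corners, and $180^\circ-\varphi$ at the other two.

We call such a rectangle a \emph{tile} if
$$20^\circ\le\varphi\le160^\circ,\qquad \varphi_u\ge0,\qquad\varphi_v\ge0.$$
On a tile $[0,U]\times[0,V]$, integration of \eqref{SG} gives
\begin{equation}\label{area}
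UV\sin20^\circ\le\varphi(U,V)-\varphi(U,0)-\varphi(0,V)+\varphi(0,0)\le UV.
\end{equation}
The Goursat problem for \eqref{SG} is globally solvable, since the sine is Lipschitz. Suppose that the data are nondecreasing with $\varphi(0,0)\ge20^\circ$, and enlarge the rectangle continuously from a degenerate one. As long as $0<\varphi<\pi$, \eqref{SG} preserves $\varphi_u,\varphi_v\ge0$. Hence the rectangle remains a tile until the value at its upper right corner reaches $160^\circ$. By \eqref{area}, this happens before $UV$ becomes too large.

\begin{Definition}
A \emph{cell} is a closed region of $\Hp$ with signed boundary, of one of the following two types. In both, $a\in[20^\circ,100^\circ]$.
\begin{itemize}
\item[(I)] The boundary consists of a smooth compact arc, the \emph{base}, and two geodesic rays from its endpoints, the \emph{first} and \emph{second walls}. The interior angle is $a$ at the first wall and $90^\circ$ at the second. The base bends away from the cell, with total turning $110^\circ-a$. The base and the second wall have the same sign, and the first wall has the opposite sign.
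\item[(II)] The cell is a wedge of angle $a$ between two geodesic rays, its \emph{walls}, which have opposite signs.
\end{itemize}
\end{Definition}

\begin{Lemma}\label{wedge}
Every curve made of a ray, an arc and a ray, with the angles and bending in {\rm(I)}, is simple and thus bounds a cell. If $q$ lies on a wall of any cell, then the cell contains a wedge of angle $20^\circ$ with vertex $q$.
\end{Lemma}

\begin{proof}
By the Gauss-Bonnet formula, the total turning of a simple closed curve in $\Hp$, corners included, exceeds $360^\circ$ in absolute value. The curve in (I) turns by $180^\circ-a$, then by $-(110^\circ-a)$, and then by $90^\circ$. So each of its subarcs has total turning between $-90^\circ$ and $160^\circ$. The same is true in (II). If the curve were not simple it would contain a simple loop, whose closing corner adds at most $180^\circ$ in absolute value. This is impossible.

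Now let $q$ be an interior point of a wall. Consider a ray from $q$ into the cell at an angle less than $20^\circ$ to the unbounded part of the wall. If it met the boundary again, its initial segment and a subarc of the boundary would form a simple closed curve with total turning less than $20^\circ+160^\circ+180^\circ$ in absolute value. Hence all these rays stay in the cell. The endpoint of a wall is treated by passing to the limit.
\end{proof}

\subsection{Subdivision}

\begin{Lemma}\label{sub}
Every cell $C$ is the union of at most two tiles and at most seven cells, its \emph{children}, with disjoint interiors. Their signs agree on common arcs and agree with those of $\partial C$.
\end{Lemma}

\begin{proof}
We describe the pieces and how they are glued, and then check that they fill $C$.

\smallskip\noindent
\emph{Step 1: Tiles for type {\rm(I)}.} Parametrize the base by arc length $u\in[0,\ell]$ from the first wall, and let $\kappa(u)$ be its turning on $[0,u]$. Solve \eqref{SG} with
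$$\varphi_1(u,0)=a+\kappa(u),\qquad \varphi_1(0,v)=a.$$
Since $\varphi_1(\ell,0)=110^\circ$, there is a $V>0$ for which $Q_1=[0,\ell]\times[0,V]$ is a tile with $\varphi_1(\ell,V)=150^\circ$. Next solve \eqref{SG} for $u\ge\ell$ with
$$\varphi_2(\ell,v)=\varphi_1(\ell,v)-90^\circ,\qquad \varphi_2(u,0)=20^\circ.$$
Since $\varphi_2(\ell,V)=60^\circ$, there is a $U>0$ for which $Q_2=[\ell,\ell+U]\times[0,V]$ is a tile with $\varphi_2(\ell+U,V)=160^\circ$. By \eqref{area}, there are absolute constants $c_1,c_2>0$ with
\begin{equation}\label{size}
\ell V\ge c_1,\qquad (\ell+U)V\le c_2.
\end{equation}

Give the $u$-sides of both tiles the sign of the base. Lay the side $v=0$ of $Q_1$ along the base and its geodesic side $u=0$ along the first wall. Glue $Q_2$ to $Q_1$ along $u=\ell$, where the geodesic curvatures agree. At $(\ell,0)$ the two tiles have angles $70^\circ$ and $20^\circ$, so the geodesic side $v=0$ of $Q_2$ lies along the second wall.

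Three sides remain free: the sides $\gamma_1\subset Q_1$ and $\gamma_2\subset Q_2$ on $v=V$, and the side $\gamma_3\subset Q_2$ on $u=\ell+U$. The unfilled angles at their four endpoints, from the first wall to the second, are
$$a,\qquad 360^\circ-150^\circ-120^\circ=90^\circ,\qquad 200^\circ,\qquad 20^\circ.$$
Divide the second as $70^\circ+20^\circ$ by one geodesic ray, and the third as $100^\circ+40^\circ+60^\circ$ by two.

\smallskip\noindent
\emph{Step 2: The tile for type {\rm(II)}.} Solve \eqref{SG} with $\varphi=a$ on both axes, and take the square tile whose upper right value is $160^\circ$. Lay its two geodesic sides along the walls, with their signs. Its free sides $\gamma_4,\gamma_5$ leave the unfilled angles $a$, $200^\circ$, $a$. Divide the middle one as $60^\circ+80^\circ+60^\circ$ by two geodesic rays.

\smallskip\noindent
\emph{Step 3: The children.} Each free side now has a ray at either end, which is either new or the remaining part of a wall of $C$. The side bends away from the region between these rays, with the following angles.
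$$
\begin{array}{c|cccc}
 &\gamma_1&\gamma_2&\gamma_3&\gamma_4,\ \gamma_5\\ \hline
\text{end angles }a',a''& a,\ 70^\circ&20^\circ,\ 100^\circ&60^\circ,\ 20^\circ&a,\ 60^\circ\\
\text{total turning}&150^\circ-a&100^\circ&140^\circ&160^\circ-a
\end{array}
$$
In every column $a',a''\in[20^\circ,100^\circ]$, and the total turning equals
$$(110^\circ-a')+(110^\circ-a'').$$
Cut the side at a point which divides its turning into these two amounts, and erect the outward normal ray there. Give this ray the sign of the side, and give the two end rays the opposite sign. By Lemma \ref{wedge} we obtain two cells of type (I), with the normal ray as their common second wall.

The signs are consistent. Indeed, $\gamma_1$ and $\gamma_2$ have the same sign, and a free side which ends on a wall of $C$ has the sign opposite to that wall. The two free sides at the corner of $160^\circ$ have opposite signs, so the wedge of $40^\circ$ or $80^\circ$ there is a cell of type (II).

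\smallskip\noindent
\emph{Step 4: The pieces fill $C$.} Glue the tiles, the children and the closure of $\Hp\setminus C$ abstractly in the way described. The geodesic curvatures match along each seam, and the angles at each vertex add up to $360^\circ$. The result is a topological plane which is locally isometric to $\Hp$. Normalize its developing map to be the identity on $\Hp\setminus C$. This local isometry is proper on each of the finitely many pieces, so it is a covering of $\Hp$ and hence a bijection. It therefore embeds the tiles and the children with disjoint interiors and with union $C$.
\end{proof}

We record two features of the construction. A wall of a child is either \emph{inherited}, that is, part of a wall of $C$, or \emph{new}, in which case it is shared with another child. An inherited wall is always the first wall of a child of type (I).

\subsection{Exhaustion}

Divide $\Hp$ into four right-angled wedges with vertex $o$, give the four rays alternating signs, and apply Lemma \ref{sub} repeatedly. The tiles may become long and thin, so we have to prove that they do not accumulate.

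\begin{Theorem}\label{tiling}
Every compact subset of $\Hp$ meets only finitely many of the cells so obtained. Consequently the tiles form a locally finite covering of $\Hp$, with disjoint interiors and matching signs.
\end{Theorem}

\begin{proof}
Otherwise, by K\"onig's lemma and compactness, there are cells $C_0\supset C_1\supset\cdots$, each a child of the preceding one, with a common point $p$. For $C_n$ of type (I), write $\ell_n,U_n,V_n,Q_1^n,Q_2^n,\gamma_1^n$ for the objects in Step 1 above. If the base of $C_{n+1}$ lies in $\gamma_1^n$, then $\ell_{n+1}\le\ell_n$. So \eqref{size} gives the implication
\begin{equation}\label{star}
\text{base of }C_{n+1}\subset\gamma_1^n\ \text{ for all large }n\quad\Longrightarrow\quad\liminf_{n\to\infty}V_n>0.
\end{equation}

\smallskip\noindent
\emph{Step 1: The distance from $p$ to the walls of $C_n$ tends to infinity.} Let $D_R$ be the disc with center $p$ and radius $R$. Suppose that a new wall of $C_{n+1}$ meets $D_R$. By Lemma \ref{wedge}, another child of $C_n$ contains a circular sector of radius $1$ and angle $20^\circ$ inside $D_{R+1}$. The sectors belonging to different $n$ have disjoint interiors. By comparison of areas, this cannot happen for $n\ge n_0$, say.

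A wall of $C_n$, $n>n_0$, which meets $D_R$ has therefore been inherited at every step from $C_{n_0}$. Suppose that there are such walls for arbitrarily large $n$. Then for all $n>n_0$ the cell $C_n$ is of type (I) and passes its first wall to $C_{n+1}$, so \eqref{star} applies. The initial point of this wall advances by $V_n$ at each step along a fixed geodesic ray. Hence the wall eventually misses $D_R$, a contradiction.

\smallskip\noindent
\emph{Step 2: Conclusion.} Let $S$ be the geodesic segment from $o$ to $p$. Since $o\notin C_n$ for $n\ge1$, $S$ meets $\partial C_n$. For large $n$ it misses the walls by Step 1, so $C_n$ is of type (I) and $S$ meets its base.

Following a coordinate line, we see from \eqref{size} that each point of $Q_2^n$ is within distance
$$\min(V_n,\ell_n+U_n)\le\sqrt{c_2}$$
of a wall of $C_n$. Thus, for large $n$, $S$ also misses $Q_2^n$. As $S$ meets the base of $C_{n+1}$, this base lies in $\gamma_1^n$, and \eqref{star} applies again.

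Moreover, $S$ enters $C_n$ through its base and reaches $\gamma_1^n$ without meeting the sides $u=0$ and $u=\ell_n$ of $Q_1^n$. So it contains an arc which crosses the interior of $Q_1^n$ from $v=0$ to $v=V_n$. By \eqref{cheb} we have $g\ge\sin^2\!\varphi\,dv^2$, and this arc has length at least $V_n\sin20^\circ$. The tiles have disjoint interiors, so $S$ has infinite length, which is absurd.
\end{proof}

\section{Main Theorem and Its Proof}

\begin{Theorem}[Main Theorem]\label{main}
Let $g=B(x,y)^2dx^2+dy^2$ be a smooth metric with Gauss curvature $K=-k^2<0$.
\begin{itemize}
\item[(a)] Suppose that $g$ is defined on $\R\times[0,T)$, $0<T\le\infty$, and that $\partial_y(B^2k)>0$ for $0<y<T$. Then, for all initial data satisfying \eqref{data}, the Gauss-Codazzi system has a weak solution in $L^\infty_{loc}(\R\times[0,T))$.
\item[(b)] Suppose that $g$ is defined on $\R^2$ and that, for some continuous function $Y\ge0$,
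\begin{equation}\label{inf}
y\,\partial_y(B^2k)>0\qquad\text{whenever }|y|>Y(x).
\end{equation}
Then $(\R^2,g)$ has a $C^{1,1}_{loc}$ isometric immersion into $\R^3$.
\item[(c)] The hyperbolic plane has a $C^{1,1}$ isometric immersion into $\R^3$ whose principal curvatures satisfy
$$|\kappa_1|,\ |\kappa_2|\le\cot\frac\pi{18}<6\qquad\text{a.e.\ on }\Hp.$$
It is smooth outside a locally finite union of smooth arcs.
\end{itemize}
\end{Theorem}

\begin{proof}
(a) Lemma \ref{layer} gives a block $\{0\le y\le\tau_0\}$ with the prescribed data. Theorem \ref{fill} gives a block $\{\tau_0\le y<T\}$ with the same signs on the graph of $\tau_0$. Their union satisfies \eqref{IVP}.

(b) Take the block $\{\tau^-\le y\le\tau^+\}$ of Lemma \ref{strip}. By \eqref{inf}, Theorem \ref{fill} applies to $\{y\ge\tau^+\}$ and, after the substitution $y\mapsto-y$, to $\{y\le\tau^-\}$. In both cases we prescribe the signs of the middle block. The three blocks give a weak solution on $\R^2$, and Lemma \ref{Mar} gives the immersion.

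(c) By Theorem \ref{tiling}, the tensors \eqref{cheb} on the tiles form a weak solution on $\Hp$. Since $20^\circ\le\varphi\le160^\circ$, its principal curvatures are bounded by $\cot10^\circ$. The immersion $f$ given by Lemma \ref{Mar} satisfies $\nabla df=h\,n$, where $n$ is the unit normal. Hence $\nabla df$ is bounded, and $f$ is smooth in the interior of each tile.
\end{proof}

Condition \eqref{inf} can be checked on the curvature alone.

\begin{Corollary}\label{cor}
A smooth complete simply connected surface with $K<0$ has a $C^{1,1}_{loc}$ isometric immersion into $\R^3$ in each of the following cases:
\begin{itemize}
\item[(i)] in some geodesic coordinates, $y\,\partial_y\ln|K|\ge-\beta$ for $|y|\ge Y(x)$, where $\beta<4$ and $Y$ is continuous;
\item[(ii)] $\big|\nabla|K|^{-1/2}\big|\le q$ outside a compact set, where $0<q<2/\sqrt3$.
\end{itemize}
\end{Corollary}

\begin{proof}
We use \eqref{geo}. By symmetry it suffices to show that $\lambda>0$ for large $y>0$, locally uniformly in $x$.

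(i) Convexity in $y$ gives $B\le1+yB_y$, and $B\to\infty$ locally uniformly in $x$. Hence $y\lambda\ge1-1/B-\beta/4>0$ for large $y$.

(ii) The function $\psi=B_y/(kB)$ is nonnegative for $y\ge0$. For large $y$,
\begin{gather*}
\psi_y=k\big(1-\psi^2+\psi\,\partial_y(1/k)\big)\ge k(1-\psi^2-q\psi),\\
\lambda=k\big(\psi-\tfrac12\partial_y(1/k)\big)\ge k(\psi-q/2).
\end{gather*}
Thus $\psi_y\ge(1-3q^2/4)k>0$ wherever $\psi\le q/2$. Since $1/k$ grows at most linearly, $\int^\infty k\,dy$ diverges, locally uniformly in $x$. So $\psi$ eventually exceeds $q/2$ and stays above it.
\end{proof}

\begin{Remark}
By the theorems of Hilbert and Efimov, no surface in (ii) has a smooth isometric immersion, and $C^{1,1}$ cannot be replaced by $C^2$ in (b) or (c). In (i), no bound on $K$ or on its $x$-derivatives is required.
\end{Remark}

\begin{Remark}
Part (a) assumes strict monotonicity and gives local bounds. The special setting of \cite{CHW} allows equality and gives a uniform bound, and the nets recover this as well. In that setting $B=B(y)$ on $[0,T]$, $B'\le0$, $\lambda\ge0$, and, say, $0<\delta\le w_0\le P_0$ and $-P_0\le z_0\le0$. Extend the nonzero symbols $\tG^l_{ij}$ to Lipschitz functions of $y$ which vanish for $y\ge T+1$, keeping $\lambda\ge0$ and $\tG^2_{11}\ge0$. For the net of Lemma \ref{layer}, $w=x_u/y_u\ge0$ and $z=x_v/y_v\le0$ satisfy
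$$w_v=\big(\tG^2_{22}w-\lambda(w+z)+\tG^2_{11}w^2z\big)y_v,\qquad (\ln y_u)_v=-\big(\tG^2_{22}+\tG^2_{11}wz\big)y_v,$$
and the symmetric equations. The cubic terms have a favorable sign. So Gronwall's inequality in $y$ bounds $w$ and $-z$, and then $|\ln y_u|$, $|\ln y_v|$ and $1/w$. The net therefore extends to the half-plane $u+v\ge0$ with $J\ge c>0$, and \eqref{hdef} is a bounded solution on $\Pi_T$. The integrability condition on the data in \cite{CHW} is not needed.
\end{Remark}

Finally we show that the monotonicity hypothesis cannot be deleted from (a), or from the statement in the last remark, even though $L$ is allowed to change sign. The proof integrates the Darboux equation in divergence form, in the spirit of Heinz \cite{He}.

\begin{Theorem}\label{non}
There are $T>0$, a smooth metric $B(y)^2dx^2+dy^2$ on $\R\times[0,T]$ with $K<0$, $B(T)=1$ and $B'(T)=0$, and smooth periodic data with $z_0<0<w_0$, for which the Cauchy problem has no weak solution on $\Pi_T$.
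\end{Theorem}

\begin{proof}
Let $k(y)=e^{-jy}$ and let $B$ solve $B''=k^2B$, $B(T)=1$, $B'(T)=0$. For fixed $T$, as $j\to\infty$, we have $\int_0^Tk^2dy\to0$ and $B\to1$ in $C^1([0,T])$. Take
$$L_0=\big(1-\tfrac14\cos^4x\big)^{-1/2},\qquad M_0=-\tfrac34L_0\sin2x.$$
Since $k(0)=1$ and $|M_0|\le\sqrt3/2$, we have $w_0=(1-M_0)/L_0>0$ and $z_0=-(1+M_0)/L_0<0$. Suppose that a weak solution exists.

\smallskip\noindent
\emph{Step 1: An inequality for the data.} Extend the solution to small negative $y$ by the smooth local solution of \eqref{wz}. Lemma \ref{Mar} gives an immersion $f$ with normal $n$, which is smooth for $y\le0$. For a unit vector $e$ put
$$\phi=f\cdot e,\qquad A=d\phi\otimes d\phi-|\nabla\phi|^2g.$$
Then $|A|\le1$ and $\nabla^2\phi=(n\cdot e)h$. In the sense of distributions,
$$\dv\dv A=2\det\nabla^2\phi-K|\nabla\phi|^2=K(2-3|\nabla\phi|^2).$$
The first equality is Bochner's formula, which extends to $C^{1,1}_{loc}$ functions by mollification, and the second is the Gauss equation. Test with a function $\chi$ and integrate by parts twice in $\{y<0\}$. This gives
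\begin{equation}\label{flux}
\Big|\int_{y=0}\chi\,(\dv A)(\partial_y)\,ds\Big|\le\int_{y=0}|\nabla\chi|\,ds+\int_{y>0}\big(|\nabla^2\chi|+2k^2|\chi|\big)\,\omega
\end{equation}
for every smooth $\chi$ with compact support in $\Pi_T$.

On $y=0$ let $p_1,p_2,p_3$ be the components of $e$ in the frame $(f_x/B,f_y,n)$. Since $\dv A=\Delta\phi\,d\phi-\nabla^2\phi(\nabla\phi,\cdot)$, we have
$$(\dv A)(\partial_y)\,ds=p_3(L_0p_2-BM_0p_1)\,dx.$$
The frame equations, with $B$ and $B'$ evaluated at $0$, are
$$\frac{dp_1}{dx}=-B'p_2+L_0p_3,\quad \frac{dp_2}{dx}=B'p_1+BM_0p_3,\quad \frac{dp_3}{dx}=-L_0p_1-BM_0p_2.$$

\smallskip\noindent
\emph{Step 2: The contradiction.} Choose $e$ so that $(p_1,p_2,p_3)=(0,1/2,\sqrt3/2)$ at $x=0$. As $j\to\infty$, the solution of the frame equations converges locally uniformly to the solution for $B=1$, $B'=0$, which is
$$\big(\sin x,\ \tfrac12\cos^3x,\ L_0^{-1}\cos x\big).$$
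Hence $p_3(L_0p_2-BM_0p_1)$ converges to $\frac12\cos^4x+\frac32\sin^2x\cos^2x$, whose mean is $3/8$.

Take $\chi=\chi_0(x/T,y/T)$, where $0\le\chi_0\in C_0^\infty((-1,1)^2)$ and $\chi_0(0,0)>0$. As $j\to\infty$, the right-hand side of \eqref{flux} tends to a constant independent of $T$. The limit of the left-hand side grows linearly in $T$. So \eqref{flux} fails if we choose first $T$ and then $j$ sufficiently large.
\end{proof}

\begin{Remark}
Theorem \ref{non} concerns prescribed initial data. We have not been able to decide whether \eqref{inf} can be omitted from (b), that is, whether every complete simply connected surface with $K<0$ has a $C^{1,1}_{loc}$ isometric immersion into $\R^3$. The constant in (c) is not claimed to be optimal.
\end{Remark}

\end{document}
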